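\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\gon}{\operatorname{gon}}
\addtocounter{section}{-1}
\begin{document}
\title{A Torelli theorem for Prym--Tyurin varieties\\
and for homomorphisms of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
By Torelli's theorem an isomorphism between two principally polarized
Jacobians comes, up to sign, from an isomorphism of the curves. This fails
when Jacobians are replaced by Prym varieties. The Prym map is generically
injective in genus $\geq 7$ \cite{fs},\cite{kan1},\cite{wel1},\cite{deb1},
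but the constructions of Donagi \cite{don} and Verra \cite{ver} give
different curves with the same Prym variety. Kanev \cite{kan2} restored the
uniqueness by adding to the Prym variety two orbits of divisors in $|2\Xi|$.
Torelli's theorem also fails when isomorphisms are replaced by isogenies
\cite{mes},\cite{smi}, and the positive results in that direction
\cite{bp},\cite{mnp},\cite{lm} concern very general members of large
families.

In this paper we ask what the abelian variety determines for an
\emph{arbitrary} curve, with no additional data. We ask this for all
Prym--Tyurin varieties, that is, for all curves whose class in a principally
polarized abelian variety is $m$ times the minimal class \cite{wel2}.
Jacobians have $m=1$ and Prym varieties have $m=2$. An isogeny of level
$\ell$, i.e.\ one which pulls back a principal polarization to $\ell$ times
a principal polarization, multiplies $m$ by $\ell$.

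The examples above have a common feature. In each of them the two curves are
joined by a correspondence whose degree does not grow with the genus. For
the tetragonal construction this degree is $4$. By contrast, the classical
way of representing a homomorphism of Jacobians by a correspondence gives a
degree at least equal to the genus.

Our result is that every failure of the Torelli theorem is of this kind.
\emph{Two curves whose classes in the same principally polarized abelian
variety are multiples of the minimal class by integers $\leq m$ have a common
covering whose degree is bounded in terms of $m$ alone.} In particular this
holds for two curves whose Jacobians, or whose Prym varieties, are related by
an isogeny of bounded level. There is no hypothesis on the genus, the
gonality or the moduli of the curves.

We deduce this from a theorem on an arbitrary homomorphism
$\varphi:JX\to JY$. Up to a bounded multiple and an error of small rank,
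$\varphi$ is induced by a correspondence of bounded degree
(Theorem~\ref{main}). Suppose moreover that the self-correspondences of $X$
have few fixed points. Then neither the multiple nor the error is needed, and
a homomorphism of operator norm $\leq M$ has the form
$x\mapsto\sum c_iy_i$ with $\sum c_i^2\leq M^2$ (Theorem~\ref{exact}). For
$M=1$ this is Torelli's statement.

The proof uses the bundles on $Y$ obtained by transforming line bundles on
$X$ by means of $\varphi$. They are restrictions of Picard bundles to a
curve, as in \cite{el}. If such a bundle is very unstable, its destabilizing
subbundle comes from a correspondence, which we subtract from $\varphi$. This
step is modelled on the recovery of a spectral curve from an action of a ring
of functions \cite{kri}. If the bundles are nearly semistable and $\varphi$
has large rank, their tensor products with their duals have too many
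sections. Here the slopes of a tensor power are controlled by the law of
large numbers, as in \cite{fw}.

We do not compute the bounds, and we do not classify the correspondences
which occur. So for $m=2$ we obtain a qualitative form of Donagi's tetragonal
conjecture, not a list of exceptions. We do not know whether
Theorem~\ref{exact}, with some other bound in place of $M^2$, holds for all
curves.

\begin{center}{\bf Contents}\end{center}
0. Notation and preliminaries. 1. Correspondences of bounded degree.
2. The oscillation of a homomorphism. 3. The unstable case. 4. The nearly
semistable case. 5. Recovering the correspondence. 6. The case of few fixed
points.

\section{Notation and preliminaries}\label{s0}
We work over $\mathbb C$. Abstract curves are smooth, projective and
connected. Let $X,Y$ be curves of genera $\gamma,g$, and let $p,q$ be the
projections of $X\times Y$ to $X,Y$. We omit $p^*,q^*$ when no confusion can
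arise. The diagonal of $X\times X$ is $\Delta$.

A \emph{correspondence} is a divisor $D=\sum c_i\Gamma_i$ on $X\times Y$,
where the $\Gamma_i$ are distinct irreducible curves which are not fibres.
Let $b_i,a_i$ be the degrees of $\Gamma_i$ over $X,Y$ respectively. We put
$$
\deg_XD=\sum|c_i|b_i,\qquad \deg_YD=\sum|c_i|a_i,\qquad Q(D)=\sum c_i^2b_i .
$$
The \emph{degree} of $D$ is the larger of $\deg_XD,\deg_YD$. We write $D_x$
for the divisor cut on $\{x\}\times Y$, and $[D]:JX\to JY$ for the
homomorphism $x-x'\mapsto D_x-D_{x'}$. For general $x$, the number $Q(D)$ is
the sum of the squares of the coefficients of $D_x$.

For the following facts see \cite[Ch.~5, 11]{bl}. Let $\varphi:JX\to JY$ be
a homomorphism and $\varphi^\dagger$ its adjoint for the principal
polarizations. We put $\rk\varphi=\dim\varphi(JX)$. We denote by $T(\varphi)$
the trace, and by $\|\varphi\|^2$ the largest eigenvalue, of
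$\varphi^\dagger\varphi$ on the tangent space of $JX$. Then $T$ is a positive
definite quadratic form, $T(\varphi^\dagger)=T(\varphi)$, and $T(\varphi)$ is
the degree of the pull-back of $\Theta_Y$ to $X$. One has
$$
\rk\varphi\leq T(\varphi)\leq\|\varphi\|^2\rk\varphi .
$$
The first inequality holds because the nonzero eigenvalues of
$\varphi^\dagger\varphi$ on $H_1(X,\mathbb Z)$ are positive and have integral
product. Also $\|[D]\|$ is at most the degree of $D$. If a divisor $D$ has
intersection numbers $a,b$ with the two rulings, then
\begin{equation}\label{eT}
T([D])=ab-D^2/2 .
\end{equation}

Fix $x_0\in X$. We attach to $\varphi$ a line bundle $\cL$ on $X\times Y$, of
degree $0$ on both rulings, whose restriction to $\{x\}\times Y$ is
$\cL_x=\varphi(x-x_0)$. Then $c_1(\cL)^2=-2T(\varphi)$.

\begin{lem}\label{reduce}
Let $\varphi\neq0$, $T=T(\varphi)$ and $\rho=\rk\varphi$. There are finite
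maps $\pi:X\to\bar X$ and $\pi':Y\to\bar Y$ and a factorization
$\varphi=\pi'^*\bar\varphi\,\pi_*$ such that
$$
\deg\pi\cdot\deg\pi'=T/T(\bar\varphi)\leq T/\rho,\qquad
g(\bar X),\,g(\bar Y)\leq 4T^2/\rho .
$$
Moreover $\rk\bar\varphi=\rho$ and $\|\bar\varphi\|\leq\|\varphi\|$.
\end{lem}
{\bf Proof.} Let $\bar X$ be the normalization of the image of $X$ in $JY$.
Then $\varphi=\varphi_1\pi_*$, and the same construction for
$\varphi_1^\dagger$ gives $\pi'$. By \cite[Theorem 5.1]{deb2}, an irreducible
curve of degree $t$ which generates a polarized abelian variety of dimension
$\rho>1$ has geometric genus $<(2t-1)^2/(2\rho-2)$. This gives the bound for
the genera, which is trivial for $\rho=1$. The rest follows from
$\pi_*\pi^*=\deg\pi$. q.e.d.

\begin{lem}\label{fixed}
Let $\gamma\geq1$ and let $\Gamma\subset X\times X$ be an irreducible curve
of bidegree $(d_1,d_2)$. Put $d=d_1+d_2$. Then
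$$
\Gamma\cdot\Delta\leq\gamma d\,\bigl(2/\sqrt\gamma+\sqrt{2/d}\,\bigr).
$$
\end{lem}
{\bf Proof.} The adjunction and Hurwitz formulas give
$\Gamma^2\geq-(2\gamma-2)\min(d_1,d_2)$. So
$T([\Gamma])\leq d^2/4+\gamma d/2$ by (\ref{eT}). By (\ref{eT}) and the
Cauchy--Schwarz inequality,
$\Gamma\cdot\Delta\leq d+2\sqrt{\gamma T([\Gamma])}$. q.e.d.

\medskip
The \emph{slopes} of a vector bundle $E$ of rank $r$ on $Y$ are the $r$
slopes $\mu_i$ of its Harder--Narasimhan filtration, counted with
multiplicity. The slopes of a tensor product are the sums of the slopes of
the factors \cite[Theorem 3.1.4]{hl}. For a coherent sheaf $E$ and
$\lambda\geq0$ put
$$
I_\lambda(E)=\max_{S\subset E}\,(\deg S-\lambda\rk S).
$$
For a vector bundle this equals $\sum\max(\mu_i-\lambda,0)$. Every subsheaf
attaining the maximum then contains the term $E_{>\lambda}$ of the filtration
which carries the slopes $>\lambda$. For an integer $\nu\geq0$ put
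$$
h(\nu)=\sup\,h^0(Y,F)/\rk F ,
$$
where $F$ runs over the nonzero vector bundles, of any rank, with all slopes
$\leq\nu$. Such a bundle has no section vanishing at $\nu+1$ points, so
$h(\nu)\leq\nu+1$.

\begin{lem}\label{sections}
Every coherent sheaf $E$ on $Y$ satisfies
$h^0(E)\leq h(\nu)\rk E+I_\nu(E)$.
\end{lem}
{\bf Proof.} The torsion contributes its length to both sides, so let $E$ be
locally free. If $I_\nu(E)=0$ there is nothing to prove. Otherwise take a
subsheaf $E'$ of colength one which does not contain $E_{>\nu}$. Then
$I_\nu(E')\leq I_\nu(E)-1$ and $h^0(E)\leq h^0(E')+1$, and we conclude by
induction. q.e.d.

\medskip
In Sections~\ref{s5} and \ref{s6} we argue with sequences of triples
$(X,Y,\varphi)$. We omit the index. The word ``bounded'' and the symbols
$O,o$ refer to the sequence, and we pass freely to subsequences.

\section{Correspondences of bounded degree}\label{s1}
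Our main result is the following.

\begin{theo}\label{main}
For every $\varepsilon>0$ there is an integer $d$ with the following
property. For any curves $X,Y$ and any homomorphism $\varphi:JX\to JY$ there
are an integer $n$ with $1\leq n\leq d$ and a correspondence $D$ of degree
$\leq d$ such that
$$
\rk(n\varphi-[D])\leq\varepsilon\,T(\varphi).
$$
\end{theo}

Some error term is necessary, as one sees from multiplication by large
integers on a fixed Jacobian. The theorem has content when $T(\varphi)$ is
comparable to $\rk\varphi$, and this is the situation of the Torelli problem.

\begin{cor}\label{PT}
For every $m$ there is an integer $d$ with the following property. Let
$(A,\Xi)$ be a principally polarized abelian variety of dimension $k\geq1$.
Let $u:X\to A$ and $v:Y\to A$ be morphisms such that $u_*[X]$ and $v_*[Y]$
are $m_1$ and $m_2$ times the class $\Xi^{k-1}/(k-1)!$, where
$1\leq m_1,m_2\leq m$. Then

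(i) there is a curve with finite maps of degree $\leq d$ onto both $X$ and
$Y$;

(ii) if $A$ is simple, there are an integer $n$ with $1\leq n\leq d$ and a
correspondence $D$ of degree $\leq d$ such that $n\,u(x)-v(D_x)\in A$ does
not depend on $x$.
\end{cor}
{\bf Proof.} Denote by $u,v$ also the induced homomorphisms of the Jacobians
to $A$. The hypothesis means $uu^\dagger=m_1$ and $vv^\dagger=m_2$
\cite[\S12.2]{bl}. So $\varphi=v^\dagger u$ has rank $k$ and
$T(\varphi)=m_1m_2k$. Theorem~\ref{main} with $\varepsilon=1/(2m^2)$ gives
$\rk(n\varphi-[D])<k$. Hence $D\neq0$, and the normalization of a component
of $D$ proves (i). The homomorphism $v(n\varphi-[D])=nm_2u-v[D]$ is not
surjective, so it is zero if $A$ is simple. q.e.d.

\medskip
If $f:(A',\Xi')\to(A,\Xi)$ is an isogeny of level $\ell$, then
$ff^\dagger=\ell$. So the corollary applies with $m=\ell$ to two curves whose
Jacobians are related by an isogeny of level $\ell$. It applies with
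$m=2\ell$ to two curves with fixed point free involutions whose Prym
varieties are so related.

For a curve $X$ of genus $\gamma\geq1$ we put
$$
\fix(X)=\sup_{\Gamma}\frac{\Gamma\cdot\Delta}{\gamma\,(d_1+d_2)} ,
$$
where $\Gamma\neq\Delta$ runs over the irreducible curves of $X\times X$ and
$(d_1,d_2)$ is the bidegree. The fibres show that $\fix(X)\geq1/\gamma$. By
Lemma~\ref{fixed}, $\fix(X)$ is small as soon as $\gamma$ is large and no
$\Gamma$ of small degree has a number of fixed points comparable to $\gamma$.
This is so for a very general curve of large genus. If $X\to C$ is an
unramified double covering, projection to $C\times C$ gives
$\fix(X)\leq2\fix(C)$. If $\pi:X\to X'$ has degree $n$, its ramification
divisor has degree
\begin{equation}\label{eram}
(X\times_{X'}X-\Delta)\cdot\Delta\leq2(n-1)\,\gamma\fix(X).
\end{equation}
In particular $\gon(X)>1/\fix(X)$.

\begin{theo}\label{exact}
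For every $M>0$ there are $\delta>0$ and an integer $d$ with the following
property. Let $\fix(X)\leq\delta$ and let $Y$ be any curve. Then every
homomorphism $\varphi:JX\to JY$ with $\|\varphi\|\leq M$ equals $[D]$ for a
correspondence $D$ of degree $\leq d$. Moreover $Q(D)$ is the integer nearest
to $T(\varphi)/\gamma$, and $Q(D)\leq M^2$.
\end{theo}

As an application we extend to isogenies, for these curves, Mumford's
theorem that distinguishes Prym varieties from Jacobians \cite{mum}.

\begin{cor}\label{notjac}
For every $\ell$ there is $\delta>0$ such that, if $\fix(C)\leq\delta$, the
Prym variety of no unramified double covering of $C$ admits an isogeny of
level $\ell$ to a Jacobian.
\end{cor}
{\bf Proof.} Let $X\to C$ be the covering, $\sigma$ its involution, and
$f:P\to JY$ such an isogeny. Then $\varphi=f\circ(1-\sigma)$ satisfies
$\varphi\sigma=-\varphi$ and $\varphi\varphi^\dagger=2\ell$. For small
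$\delta$, Theorem~\ref{exact} gives $\varphi=[D]$ with $D$ of degree
$\leq d$, where $d$ depends only on $\ell$. So
$\gon(Y)\geq\gon(X)/d$ is as large as we wish.

Let $R$ be a correspondence from some curve to $Y$, of degree $<\gon(Y)$,
with $[R]=0$. Then the divisors $R_x$ are linearly equivalent, hence equal,
and so $R=0$. Taking $R=D+D\circ\sigma$ we find that every $D_x$ has degree
$0$. Taking $R=D\circ D^t-2\ell\Delta_Y$ we find that $D$ transforms the
divisor $D^t_y$ into $2\ell y$. These two facts contradict each other. q.e.d.

\section{The oscillation of a homomorphism}\label{s2}
For $a\in JY$ put
$$
j(a)=\sup_F\frac{h^0(F)-h^0(F\otimes a)}{\rk F},
$$
where $F$ runs over all nonzero vector bundles on $Y$. Clearly $j(a)\geq0$,
$j(a+a')\leq j(a)+j(a')$ and $j(y-y')\leq1$. By Riemann--Roch and Serre
duality $j(-a)=j(a)$. The \emph{oscillation} of $\varphi$ is
$$
w(\varphi)=\sup_{x,x'\in X}j(\varphi(x-x')).
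$$
It is subadditive, and $w([D])\leq\deg_XD$. In this section we show that,
after a harmless modification of $\varphi$, it is small compared to
$T(\varphi)$.

We regard $j(\varphi(x-x'))$ as a function $j$ on $X\times X$. Let $\theta$
be the pull-back of $\Theta_Y$ by $(x,x')\mapsto\varphi(x-x')$. It is nef and
has degree $T(\varphi)$ on both rulings, so $\theta^2\leq2T(\varphi)^2$ by
the Hodge index theorem.

\begin{lem}\label{spread}
Let $E\subset X\times X$ be a reduced curve on which $j\leq s$, and let
$\Gamma\not\subset E$ be an irreducible curve. Then at every point of
$\Gamma$
$$
(j-s)\,(E\cdot\Gamma)\leq\theta\cdot\Gamma .
$$
\end{lem}
{\bf Proof.} Let $F$ have rank $r$. Let $R^0,R^1$ be the direct images, on
the normalization of $\Gamma$, of the family
$F\otimes\cL_x\otimes\cL_{x'}^{-1}$. Grothendieck--Riemann--Roch gives
$\deg R^1-\deg R^0=r\,\theta\cdot\Gamma$. Twisting down and up by a large
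reduced divisor of $Y$, one sees that $R^0$ is a subsheaf, and $R^1$ a
quotient, of a direct sum of line bundles of degree $0$. Hence the torsion of
$R^1$ has length $\leq r\,\theta\cdot\Gamma$.

Let $h_\Gamma$ be the generic value of $h^0$ along $\Gamma$, and suppose that
$e=h^0(F)-sr-h_\Gamma$ is positive. Locally on $X\times X$ the cohomology of
the family is computed by a matrix. If $c$ is its generic rank along
$\Gamma$, its rank along $E$ is $\leq c-e$. So its $c\times c$ minors vanish
to order $\geq e$ along each component of $E$. Therefore the torsion of $R^1$
has length $\geq e\,(E\cdot\Gamma)$. Thus
$e\,(E\cdot\Gamma)\leq r\,\theta\cdot\Gamma$, and this is trivially true if
$e\leq0$. Since $h^0\geq h_\Gamma$ at every point of $\Gamma$, the lemma
follows. q.e.d.

\begin{prop}\label{osc}
For every $\delta>0$ there is a constant $c$ with the following property.
Suppose $T=T(\varphi)\geq c$ and $w(\varphi)>\delta T$. Then there is a
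finite map $\pi:X\to X'$ of degree $n\leq2/\delta$, with
$g(X')\leq\sqrt T+1$, such that $\psi=\varphi\circ(n-\pi^*\pi_*)$ satisfies
$$
w(\psi)\leq c\,T^{3/4},\qquad T(\psi)\leq n^2T,\qquad
\rk(n\varphi-\psi)\leq\sqrt T+1 .
$$
\end{prop}
{\bf Proof.} For $0\leq s\leq\delta T/2$ let $E(s)$ be the union of the
irreducible curves of $X\times X$ on which $j\leq s$. It is symmetric and
contains $\Delta$. None of these curves is a fibre, since otherwise
$w(\varphi)\leq2s$. Apply Lemma~\ref{spread} to a finite union of them and to
a fibre through a point where $j>\delta T$. We see that $E(s)$ is a curve of
degree $\leq2/\delta$ over each factor.

Let $N=\lceil2/\delta\rceil$ and let $T$ be so large that
$3^NT^{3/4}\leq\delta T/2$. The curves $E(3^iT^{3/4})$, $0\leq i\leq N$,
increase with $i$, so two consecutive ones coincide. Thus $E=E(s)=E(3s)$ for
some $s$ with $T^{3/4}\leq s\leq3^NT^{3/4}$. On the components of $E\circ E$
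one has $j\leq2s$, so they lie in $E$. Hence $E$ is generically an
equivalence relation. Let $n$ be its degree and $X'$ the normalization of the
image of the map $X\to X^{(n)}$, $x\mapsto E_x$. Then $\pi:X\to X'$ has
degree $n$ and $E=(\pi\times\pi)^*\Delta_{X'}$.

Suppose $g(X')\geq1$. Then $E$ has nonpositive degree on its own components.
Every other irreducible curve $\Gamma$ has a point where $j>3s$, so
$\theta\cdot\Gamma\geq2s\,E\cdot\Gamma$ by Lemma~\ref{spread}. Therefore
$\theta-2sE$ is nef, and
$$
0\leq(\theta-2sE)^2\leq2T^2-4s^2n^2(2g(X')-2).
$$
This gives $g(X')\leq\sqrt T+1$, and with it the bound for the rank.

If $\pi(z)=\pi(x)$, then $j(\varphi(x-z))\leq s$. Hence $w(\psi)\leq2ns$.
Finally $n-\pi^*\pi_*$ is $n$ times an orthogonal projector, so
$T(\psi)\leq n^2T$. q.e.d.

\section{The unstable case}\label{s3}
Let $k\geq1$ and let $G$ be a general line bundle on $X$ with $\chi(G)=-k$.
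The effective classes of this degree have codimension $\geq2$, so
$G\otimes\cL$ has no sections on any fibre of $q$. Hence
$$
U(G)=R^1q_*(G\otimes\cL)
$$
is a vector bundle of rank $k$ on $Y$. By Riemann--Roch on $X\times Y$ its
degree is $T(\varphi)$. For a large reduced divisor $Z$ on $X$ it is a
quotient of $\bigoplus_{x\in Z}\cL_x$, so its slopes are $\geq0$. We denote
by $\mu_k(\varphi)$ its largest slope for general $G$. For $x\in X$ there is
an exact sequence
\begin{equation}\label{ehecke}
0\longrightarrow\cL_x\longrightarrow U(G(-x))\longrightarrow U(G)
\longrightarrow0 .
\end{equation}

\begin{prop}\label{peel}
Let $L\geq1$ and $K\geq20L$ be integers and let $\lambda>0$. Suppose
$T(\varphi)\leq L\lambda$ and $\mu_K(\varphi)>\lambda$. Then there is an
effective correspondence $D$ such that
$$
\deg_YD\leq L,\qquad\deg_XD\leq4T(\varphi)/K,\qquad
T(\varphi+[D])\leq T(\varphi)-\lambda .
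$$
\end{prop}
{\bf Proof.} Put $S(G)=U(G)_{>\lambda}$. Its rank is $<L$. For general $G$
with $\chi(G)=-k$ and general $x$, the sequence (\ref{ehecke}) induces a map
$S(G(-x))\to S(G)$. We call $k$ \emph{good} if this map is an isomorphism at
the generic point of $Y$.

\medskip
{\bf Claim 1.} {\it There is $k$ with $K/2\leq k\leq K-2$ such that $k$ and
$k+1$ are good. For this $k$ one has $S(G)\neq0$.}\\
{\bf Proof.} Let $I_k$ be the general value of $I_\lambda(U(G))$. The kernel
of $S(G(-x))\to S(G)$ is a subsheaf of $\cL_x$, so it has rank $\leq1$ and
degree $\leq0$. Hence $I_{k+1}\leq I_k$, and $I_{k+1}\leq I_k-\lambda$ if the
kernel is nonzero. Now $I_1\leq L\lambda$ and $I_K>0$. So $S(G)\neq0$ for
$k\leq K$, and the kernel is nonzero for fewer than $L$ values of $k<K$. At
these values the rank of $S$ grows by at most one. At the remaining values
which are not good it drops. So fewer than $3L$ values of $k<K$ are not good,
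whereas at least $10L$ values satisfy $K/2\leq k<K$. q.e.d.

\medskip
Fix such a $k$ and put $a=\rk S(G)$. Let $\kappa=\mathbb C(Y)$, and let $N_G$
be the line bundle induced by $G\otimes\cL$ on the curve $X_\kappa$. The
generic fibre of $S(G)$ is a subspace $\Sigma(G)\subset H^1(X_\kappa,N_G)$.
We represent cohomology classes by principal parts. A principal part for
$N_G$ whose support does not contain $x$ is also a principal part for
$N_G(-x)$.

\medskip
{\bf Claim 2.} {\it Let $G$ be general with $\chi(G)=-k$ or $-k-1$. Every
class in $\Sigma(G)$ has a unique representative $P$ whose class in
$H^1(N_G(-x))$ lies in $\Sigma(G(-x))$ for general $x\in X$.}\\
{\bf Proof.} Let $P_0$ be any representative. Since $H^0(N_G)=0$, the unique
lift of the class to $\Sigma(G(-x))$ is represented by $P_0+c(x)$ for a
unique $c(x)\in N_G/N_G(-x)$. The subbundles $S(G(-x))$ form an algebraic
family over a dense open subset of $X$, so $c$ is a rational section of
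$N_G$. Changing $P_0$ by the principal part of a rational section $u$ changes
$c$ by $u$. So there is exactly one representative with $c=0$. q.e.d.

\medskip
These representatives form a $\kappa$-vector space $\cP(G)$ of dimension $a$.
Let $\mathbf k_0\subset\mathbb C$ be a countable algebraically closed field
of definition of $X,Y,\cL$.

\medskip
{\bf Claim 3.} {\it Let $\chi(G)=-k$ and let $(G,x)$ be generic over
$\mathbf k_0$. Then $x$ is not in the support of $\cP(G)$, and
$\cP(G(-x))=\cP(G)$.}\\
{\bf Proof.} The first assertion holds because $x$ is generic over a field of
definition of $G$. Let $P\in\cP(G)$ and let $x'$ be a further generic point.
The class of $P$ lies in $\Sigma(G(-x))$. Its lift to $\Sigma(G(-x-x'))$ is
represented by $P+c'$ with $c'\in N_G/N_G(-x')$. Projecting to
$\Sigma(G(-x'))$, we see that $P+c'$ and $P$ represent two lifts of the same
class of $\Sigma(G)$. Hence $c'=0$ and $P\in\cP(G(-x))$. The two spaces have
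the same dimension. q.e.d.

\medskip
Choose distinct $\alpha,\beta\in\mathbb C\setminus\mathbf k_0$, and take $G$
generic over the algebraic closure of $\mathbf k_0(\alpha,\beta)$. For a
nonconstant $u\in\mathbf k_0(X)$ put $f=(u-\alpha)/(u-\beta)$. Write
$\operatorname{div}f=\sum(x_i-x_i')$. None of these points is defined over
$\mathbf k_0$. So Claim 3 applies to every link of the chain
$$
G\supset G(-x_1)\subset G(-x_1+x_1')\supset G(-x_1+x_1'-x_2)\subset\cdots
\subset G(-\operatorname{div}f).
$$
Hence the support of $\cP(G)$ avoids $\operatorname{div}f$, and
$\cP(G(-\operatorname{div}f))=\cP(G)$. But multiplication by $f$ is an
isomorphism of $G$ onto $G(-\operatorname{div}f)$. Therefore
$f\cP(G)=\cP(G)$.

Let $D$ be the smallest effective divisor of $X_\kappa$ with
$\cP(G)\subset N_G(D)/N_G$. Finitely many of the functions $u$ embed $X$ in a
product of projective lines, so the functions $f$ generate the
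$\kappa$-algebra $\cO_D$. Thus $\cP(G)$ is an $\cO_D$-submodule, and by the
minimality of $D$
$$
\cP(G)=N_G(D)/N_G,\qquad\deg D=a .
$$
Denote by $D$ also the closure in $X\times Y$, and let $b$ be its
intersection number with a fibre of $p$. By Claim 3, $D$ does not change when
$G$ is twisted by $\sum_{i=1}^\gamma(x_i'-x_i)$ with generic $x_i,x_i'$. So
we may assume that $G$ is general with respect to $D$ as well.

Since $k-a\geq K/4\geq1$, the bundle $G\otimes\cL(D)$ then has no sections on
any fibre of $q$. We obtain an exact sequence of vector bundles
$$
0\longrightarrow q_*(G\otimes\cL(D)|_D)\longrightarrow U(G)\longrightarrow
R^1q_*(G\otimes\cL(D))\longrightarrow0 .
$$
The first term has generic fibre $\Sigma(G)$, so it equals $S(G)$. The bundle
$\cL(D)$ differs from the line bundle attached to $\varphi+[D]$ by pull-backs
of line bundles of degree $a$ on $X$ and of degree $b$ on $Y$. Hence the
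degree of the last term is
$$
T(\varphi+[D])+(k-a)b=T(\varphi)-\deg S(G)\leq T(\varphi)-\lambda .
$$
This gives the required inequalities. It remains to discard the components of
$D$ which are fibres. Proposition~\ref{peel} is proved. q.e.d.

\section{The nearly semistable case}\label{s4}
Fix $K\geq1$ and a reduced divisor $Z$ of degree $2K$ on $X$. Let $G$ be
general with $\chi(G)=-K$, and put $G'=G(Z)$, so that $\chi(G')=K$. Consider
the bundles of rank $K$
$$
U=R^1q_*(G\otimes\cL),\qquad
W=R^1q_*(\omega_X\otimes G'^{-1}\otimes\cL^{-1}).
$$
By relative duality
$$
U^*=q_*(\omega_X\otimes G^{-1}\otimes\cL^{-1}),\qquad
W^*=q_*(G'\otimes\cL).
$$
Both $U$ and $W$ have degree $T=T(\varphi)$. Their slopes lie between $0$ and
$$
\mu=\max(\mu_K(\varphi),\mu_K(-\varphi)).
$$
We prove a lower and an upper bound for the number $h(\nu)$, which depends
only on $Y$ and $\nu$.

\begin{prop}\label{lower}
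If $2\mu\leq\nu$, then $h(\nu)\geq\rk\varphi/K^2$.
\end{prop}
{\bf Proof.} There is an exact sequence
$$
0\longrightarrow W^*\longrightarrow\bigoplus_{x\in Z}\cL_x\longrightarrow U
\longrightarrow0 ,
$$
whose middle term does not depend on $G$. Twisting $G$ by $z\in JX$ twists
$\det U$ by $-\varphi(z)$. So, as $G$ varies, we see that the Quot scheme of
the middle term has dimension $\geq\rk\varphi$ at this point. Its tangent
space is $H^0(U\otimes W)$, and the slopes of $U\otimes W$ are $\leq2\mu$.
q.e.d.

\medskip
For subspaces $V\subset H^1(\cO_Y)$ and $H\subset H^0(E)$ we denote by
$V\cdot H\subset H^1(E)$ the span of the cup products.

\begin{lem}\label{cup}
Let $E$ be a vector bundle and let $\dim V\geq3\nu+2$. Then
$$
\dim V\cdot H\geq2\dim H-h(\nu)\rk E-3I_\nu(E).
$$
\end{lem}
{\bf Proof.} Let $c$ be the rank of the subsheaf generated by $H$. By
Lemma~\ref{sections}, $\dim H\leq(\nu+1)c+I_\nu(E)$. Choose an injection
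$\cO_Y^c\to E$ given by sections in $H$. One has
$I_\nu(E/\cO_Y^c)\leq I_\nu(E)+\nu c$. So the kernel of
$H^1(\cO_Y)^c\to H^1(E)$ has dimension at most
$$
h^0(E/\cO_Y^c)\leq h(\nu)\rk E+I_\nu(E)+\nu c .
$$
Hence $\dim V\cdot H\geq2(\nu+1)c-h(\nu)\rk E-I_\nu(E)$. q.e.d.

\begin{prop}\label{upper}
If $\rk\varphi\geq3\nu+2$, then
$h(\nu)\leq92K\,w(\varphi)+46\sqrt{\mu T}$.
\end{prop}
{\bf Proof.} Put $w=w(\varphi)$, $h=h(\nu)$ and $B=U\oplus W^*$. The bundle
$B$ has rank $2K$ and degree $0$.

For a vector bundle $E$ on $Y$ put $R^{\pm}(E)=p_*(\cL^{\pm1}\otimes E)$.
These are vector bundles on $X$ of rank $\geq h^0(E)-w\rk E$. The two Leray
spectral sequences give
$$
H^0(W^*\otimes E)=H^0(G'\otimes R^+(E)),\qquad
H^0(U\otimes E)\supset H^1(G\otimes R^+(E)).
$$
Since $\chi(G')-\chi(G)=2K$, Riemann--Roch on $X$ yields
\begin{equation}\label{eplus}
h^0(B\otimes E)\geq2K\,(h^0(E)-w\rk E)+h^1(G'\otimes R^+(E)).
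\end{equation}
In the same way the subspace
$$
H^\flat(E)=H^0(U^*\otimes E)\oplus
H^1(X,\omega_X\otimes G'^{-1}\otimes R^-(E))\ \subset\ H^0(B^*\otimes E)
$$
satisfies
\begin{equation}\label{eminus}
\dim H^\flat(E)\geq2K\,(h^0(E)-w\rk E).
\end{equation}
So tensoring by $B$ or $B^*$ loses almost no sections per unit of rank. We
shall see that the last term of (\ref{eplus}) is a definite gain when $E$
contains factors $B^*$.

For $x\in X$ let $s_x\in H^0(W\otimes\cL_x)$ be the evaluation map
$W^*\to\cL_x$. Let $\eta_x\in H^1(W^*\otimes\cL_x^{-1})$ be the class of the
extension
\begin{equation}\label{eeta}
0\longrightarrow W^*\longrightarrow q_*(G'(x)\otimes\cL)\longrightarrow\cL_x
\longrightarrow0 .
\end{equation}
Both are defined up to nonzero scalars. We regard $s_x$ as having values in
$B^*\otimes\cL_x$, and $\eta_x$ as having values in $B\otimes\cL_x^{-1}$. Let
$V\subset H^1(\cO_Y)$ be the tangent space of $\varphi(JX)$.

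\medskip
{\bf Claim 1.} {\it The contractions $v_x=\langle\eta_x,s_x\rangle$, for $x$
outside any finite set, span $V$. Contraction with $\eta_x$ annihilates
$H^\flat(E)$.}\\
{\bf Proof.} The push-out of (\ref{eeta}) by $s_x$ is the restriction of
$\cL$ to $2x\times Y$, regarded as an extension of $\cL_x$ by itself. So
$v_x$ is the derivative at $x$ of the map $x\mapsto\cL_x$. This proves the
first assertion.

Contraction with $\eta_x$ is zero on $H^0(U^*\otimes E)$. On
$H^0(W\otimes E)$ it is the obstruction to lifting a section along the dual
of (\ref{eeta}), that is, to
$R^1q_*(\omega_X\otimes G'^{-1}(-x)\otimes\cL^{-1})\otimes E$. The classes in
$H^1(X,\omega_X\otimes G'^{-1}\otimes R^-(E))$ do lift, since they come from
$H^1(X,\omega_X\otimes G'^{-1}(-x)\otimes R^-(E))$. q.e.d.

\medskip
Let $F$ be a nonzero bundle with slopes $\leq\nu$. For $0\leq m,k\leq2K$ put
$$
E_{m,k}=F\otimes(B^*)^{\otimes m}\otimes B^{\otimes k},\qquad
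r_{m,k}=\rk E_{m,k},\qquad a_{m,k}=h^0(E_{m,k})/r_{m,k}.
$$
For $m\geq1$ let $\alpha_{m,k}r_{m,k}$ be the codimension of
$H^\flat(E_{m-1,k})$ in $H^0(E_{m,k})$. Each of the $m$ factors $B^*$ gives
such a subspace. Let $H_{m,k}$ be their intersection, so that
\begin{equation}\label{eH}
\dim H_{m,k}\geq(a_{m,k}-m\alpha_{m,k})\,r_{m,k}.
\end{equation}
Finally put $\beta_{m,k}=\dim(V\cdot H_{m,k})/r_{m,k}$.

\medskip
{\bf Claim 2.} {\it One has
$h^1(G'\otimes R^+(E_{m+1,k}))\geq(m+1)\dim(V\cdot H_{m,k})$.}\\
{\bf Proof.} Put $E=E_{m+1,k}$. The Leray spectral sequences give
$$
H^1(G'\otimes R^+(E))\subset H^1(X\times Y,G'\otimes\cL\otimes E)
=H^1(Y,W^*\otimes E).
$$
For $x$ outside a finite set, the fibre of $R^+(E)$ at $x$ is
$H^0(\cL_x\otimes E)$. If $\xi$ lies in this space, then $\eta_x\otimes\xi$
is the coboundary of $\xi$ for the inclusion $G'\subset G'(x)$. Hence it lies
in the subspace $H^1(G'\otimes R^+(E))$.

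Take for $\xi$ a section $\sigma\in H_{m,k}$ with $s_x$ inserted as the
$i$-th of the $m+1$ factors $B^*$. Contract the factor $W^*$ of
$\eta_x\otimes\xi$ with the $l$-th factor $B^*$. By Claim 1 the result is
$v_x\cdot\sigma$ for $l=i$ and zero for $l\neq i$. So the $m+1$ contractions
map $H^1(G'\otimes R^+(E))$ onto a subspace of $H^1(E_{m,k})^{m+1}$ which
contains $(V\cdot H_{m,k})^{m+1}$. q.e.d.

\medskip
From (\ref{eplus}) we have $a_{m,k+1}\geq a_{m,k}-w$. From (\ref{eminus}),
(\ref{eplus}) and Claim 2 we have
\begin{align}
a_{m,k}&\geq a_{m-1,k}-w+\alpha_{m,k},\label{e1}\\
a_{m+1,k+1}&\geq a_{m+1,k}-w+\frac{m+1}{4K^2}\,\beta_{m,k}.\label{e2}
\end{align}

The slopes of $B$ and of $B^*$ have mean $0$ and mean square $\leq\mu T/K$.
So the slopes of $(B^*)^{\otimes m}\otimes B^{\otimes k}$ have mean square
$\leq(m+k)\mu T/K\leq4\mu T$. Hence
$I_\nu(E_{m,k})\leq2\sqrt{\mu T}\,r_{m,k}$. Put
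$$
e=4Kw+2\sqrt{\mu T}+(h-a_{0,0}).
$$
Each of the at most $4K$ factors lowers $a_{m,k}$ by at most $w$. Together
with Lemma~\ref{sections} this gives
$$
h-e\leq a_{m,k}\leq h+e\qquad(0\leq m,k\leq2K).
$$
Summing (\ref{e1}) over $m$ and (\ref{e2}) over $k$ we obtain
\begin{equation}\label{esums}
\sum_{m=1}^{2K}\alpha_{m,k}\leq3e,\qquad\quad
\sum_{k=0}^{2K-1}\beta_{m,k}\leq12Ke\quad\mbox{for }K\leq m<2K .
\end{equation}
On the other hand Lemma~\ref{cup} and (\ref{eH}) give
$$
\beta_{m,k}\geq2a_{m,k}-2m\alpha_{m,k}-h-3e\geq h-5e-4K\alpha_{m,k}.
$$
Sum this over $K\leq m<2K$ and $0\leq k<2K$. By (\ref{esums}),
$$
12K^2e\geq2K^2(h-5e)-24K^2e ,
$$
that is, $h\leq23e$. We may choose $F$ with $a_{0,0}$ arbitrarily close to
$h$. Proposition~\ref{upper} is proved. q.e.d.

\section{Recovering the correspondence}\label{s5}
We first combine the two preceding sections to bound the degree over $Y$.

\begin{prop}\label{oneside}
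For every $\varepsilon>0$ there are $\delta>0$ and an integer $a$ with the
following property. Let $t\geq1/\delta$, and let $\psi:JX\to JY$ satisfy
$T(\psi)\leq t$ and $w(\psi)\leq\delta t$. Then there is a correspondence $D$
with
$$
\deg_YD\leq a,\qquad T(\psi-[D])\leq T(\psi),\qquad
\rk(\psi-[D])\leq\varepsilon t .
$$
\end{prop}
{\bf Proof.} Given an integer $L\geq1$ and integers $K_0,\dots,K_L\geq20L$,
consider the following procedure. Start with $\psi_0=\psi$. If both numbers
$\mu_{K_i}(\pm\psi_i)$ are $\leq t/L$, stop. Otherwise apply
Proposition~\ref{peel} to $\psi_i$ or $-\psi_i$ with $\lambda=t/L$. This
gives $\psi_{i+1}=\psi_i\pm[D_i]$ with
$$
\deg_YD_i\leq L,\qquad w(\psi_{i+1})\leq w(\psi_i)+4t/K_i,\qquad
T(\psi_{i+1})\leq T(\psi_i)-t/L .
$$
The procedure stops at some $i\leq L$. If then $\rk\psi_i\leq\varepsilon t$,
we have the required $D$, with $\deg_YD\leq L^2$. We run the procedure twice,
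each time starting from $\psi$, with constants depending only on
$\varepsilon$. Suppose that both runs end with rank $>\varepsilon t$.

We may assume $\varepsilon t\geq20$. Put $\nu=\lfloor\varepsilon t/4\rfloor$,
so that $\varepsilon t/5\leq\nu$ and $3\nu+2\leq\varepsilon t$. In the first
run take $L=\lceil10/\varepsilon\rceil$ and all $K_i$ equal to
$K=20\lceil10/\varepsilon\rceil$. Proposition~\ref{lower}, applied to the
outcome, gives
$$
h(\nu)\geq\varepsilon t/K^2 .
$$
In the second run take a large $L$ and $K_i=20LR^{L-i}$ with an integer
$R\geq2$. If it stops at $i$, then
$K_i\,w(\psi_i)\leq(20LR^L\delta+8/R)\,t$. Proposition~\ref{upper}, applied
to the outcome, gives
$$
h(\nu)\leq\bigl(92\,(20LR^L\delta+8/R)+46/\sqrt L\,\bigr)\,t .
$$
Choosing $L$ and $R$ large, and then $\delta$ small, we get a contradiction.
q.e.d.

\medskip
The next lemma shows that components of large degree over $X$ can be
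neglected.

\begin{lem}\label{neglect}
Consider a sequence of irreducible correspondences $\Gamma\subset X\times Y$
such that $\deg_Y\Gamma$ is bounded, $\deg_X\Gamma\to\infty$ and
$\gamma\to\infty$. Then $\rk[\Gamma]=o(\gamma+g)$ along a subsequence.
\end{lem}
{\bf Proof.} Let $Z\to Y$ be the Galois closure of the normalization of
$\Gamma$. We may assume that its group $\mathcal G$ is fixed. The induced map
$f:Z\to X$ has degree $e\to\infty$. For $\sigma\in\mathcal G$ the image of
$(f,f\sigma):Z\to X\times X$ has bidegree $(d_\sigma,d_\sigma)$. We may
assume that each $d_\sigma$ is bounded or tends to infinity. The elements of
the first kind form a subgroup $\mathcal H$ which contains the stabilizer of
$f$.

If $\sigma\notin\mathcal H$, the fixed points of $\sigma$ are coincidences of
$f$ and $f\sigma$. By Lemma~\ref{fixed} their number is $o(e\gamma)$. Put
$Y_1=Z/\mathcal H$. By the Hurwitz formula
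$$
|\mathcal H|\,(2g(Y_1)-2)=|\mathcal G|\,(2g-2)
+\sum_{\sigma\notin\mathcal H}\#\operatorname{Fix}(\sigma)=O(g)+o(e\gamma).
$$

The sum of the distinct maps $f\sigma$, $\sigma\in\mathcal H$, defines a map
of $Y_1$ to a symmetric power of $X$. Let $Y_0$ be the normalization of its
image. By the definition of $\mathcal H$, the $e$ points of a general fibre
of $f$ have a bounded number of images in $Y_0$. So the degree of
$Y_1\to Y_0$ is at least a fixed positive multiple of $e$, and
$g(Y_0)=o(\gamma+g)$.

The correspondence $\Gamma$ is obtained from the universal divisor on
$X\times Y_0$ by pull-back to $X\times Y_1$ and push-forward to $X\times Y$.
Hence $[\Gamma]$ factors through $JY_0$. q.e.d.

\medskip
{\bf Proof of Theorem~\ref{main}.} Suppose the theorem fails for some
$\varepsilon$, and take a sequence of counterexamples, one for each $d$. It
suffices to find, along a subsequence, bounded $n\geq1$ and $D$ of bounded
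degree with $\rk(n\varphi-[D])\leq\varepsilon T$, where $T=T(\varphi)$.

We have $\rk\varphi>\varepsilon T$, since otherwise $D=0$ would do. So the
maps $\pi,\pi'$ of Lemma~\ref{reduce} have bounded degrees, and a solution
for $\bar\varphi$ pulls back to a solution for $\varphi$. Replacing $\varphi$
by $\bar\varphi$, we may assume that $\gamma$ and $g$ are $O(T)$.

Suppose $T$ is bounded. For a general line bundle $N$ of degree $g$ on $Y$,
pull back the theta divisor by $(x,y)\mapsto N\otimes\cL_x(-y)$. The
resulting divisor induces $\varphi$ and has degrees $g$ and $T$ over the two
factors. This is a solution.

So let $T\to\infty$. Then $\gamma\geq\rk\varphi\to\infty$. There are a fixed
$n\geq1$ and homomorphisms $\psi$ with
$$
w(\psi)=o(T),\qquad T(\psi)\leq n^2T,\qquad\rk(n\varphi-\psi)=o(T).
$$
Indeed, if $w(\varphi)=o(T)$ along a subsequence we take $\psi=\varphi$, and
otherwise we apply Proposition~\ref{osc}. By Proposition~\ref{oneside} with
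$t=n^2T$, there is $D$ with $\deg_YD$ bounded and
$\rk(\psi-[D])\leq\varepsilon T/2$.

The number of components of $D$ and their coefficients are bounded. We may
assume that the degree of each component over $X$ is bounded or tends to
infinity. Remove the components of the second kind. By Lemma~\ref{neglect}
this changes $[D]$ by a homomorphism of rank $o(T)$. Now $D$ has bounded
degree and $\rk(n\varphi-[D])\leq\varepsilon T/2+o(T)$. q.e.d.

\section{The case of few fixed points}\label{s6}
When $\fix(X)$ is small, the trace form measures the size of a
correspondence.

\begin{lem}\label{trace}
For every correspondence $D$ on $X\times Y$
$$
|\,T([D])-\gamma\,Q(D)\,|\leq\fix(X)\cdot\deg_YD\cdot\gamma\,Q(D).
$$
\end{lem}
{\bf Proof.} Take a covering $Z\to Y$, of degree $N$, over which $D$ becomes
a combination, with coefficients $c_i$, of the graphs of distinct maps
$f_i:Z\to X$. Let $e_i=\deg f_i$. Then
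$$
\sum|c_i|=\deg_YD,\qquad\sum c_i^2e_i=N\,Q(D),\qquad
T\Bigl(\sum c_if_i^*\Bigr)=N\,T([D]).
$$
We have $T(f_i^*)=\gamma e_i$. For $i\neq l$, the inner product of $f_i^*$
and $f_l^*$ is $(e_i+e_l-n_{il})/2$ by (\ref{eT}), where
$$
0\leq n_{il}=\deg(f_i,f_l)^*\Delta\leq\gamma\fix(X)(e_i+e_l).
$$
Since $\gamma\fix(X)\geq1$, this inner product has absolute value at most
$\gamma\fix(X)(e_i+e_l)/2$. It remains to sum over $i,l$. q.e.d.

\medskip
{\bf Proof of Theorem~\ref{exact}.} Consider a sequence with $\fix(X)\to0$,
$\varphi\neq0$ and $\|\varphi\|\leq M$. Then $\gamma\to\infty$. It suffices
to show that $\varphi=[D]$ with $D$ of bounded degree along a subsequence.
Indeed, Lemma~\ref{trace} then gives
$Q(D)=T(\varphi)/\gamma+o(1)\leq M^2+o(1)$, and $Q(D)$ is an integer.

By (\ref{eram}) and the Hurwitz formula, if $X\to X'$ has bounded degree,
then $g(X')/\gamma$ is bounded away from $0$. Together with
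Lemma~\ref{reduce} this shows:

\medskip
\noindent(*) {\it a homomorphism from $JX$ to a Jacobian which has bounded
norm and rank $o(\gamma)$ is eventually zero.}

\medskip
\noindent In particular $T=T(\varphi)$ is comparable to $\gamma$. Using only
the map $\pi'$ of Lemma~\ref{reduce}, we may assume $g=O(\gamma)$. Also
$g\geq\rk\varphi\to\infty$. We have $w(\varphi)=o(T)$, since otherwise
Proposition~\ref{osc} would give a map of bounded degree from $X$ to a curve
of genus $o(\gamma)$.

Apply Proposition~\ref{oneside} with $t=T$. Let $\varepsilon$ tend to $0$ so
slowly that its hypotheses hold and $a\cdot\fix(X)\leq1/2$. We get $D$ with
$\rk(\varphi-[D])=o(\gamma)$ and $T([D])\leq4T\leq4M^2\gamma$. By
Lemma~\ref{trace}, $Q(D)\leq8M^2$. So $\deg_XD$ is bounded, and so are the
number of components of $D$ and their coefficients.

We may assume that the degree of each component over $Y$ is bounded or tends
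to infinity. Remove the components of the second kind. By
Lemma~\ref{neglect}, with $X$ and $Y$ interchanged, we still have
$\rk(\varphi-[D])=o(\gamma)$. Now $D$ has bounded degree, so $\varphi-[D]$
has bounded norm. By (*) it is zero. q.e.d.

\medskip
{\bf Remark.} The tetragonal construction over a base of positive genus gives
an isogeny $s$ of level $4$ between Prym varieties. In \cite{il} it is stated
that $s$ is divisible by $2$. The argument there deduces this from the level
being $4$, which does not imply it. When the covering curve has sufficiently
small $\fix$, divisibility is in fact excluded. Indeed, $s\circ(1-\sigma)$ is
induced by a correspondence of bounded degree with coefficients $\pm1$. By
Theorem~\ref{exact} and Lemma~\ref{trace} this correspondence would itself be
divisible by $2$.

\begin{thebibliography}{99}
\bibitem{bp} F. Bardelli, G. P. Pirola, Curves of genus $g$ lying on a
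$g$-dimensional Jacobian variety, Invent. Math. 95 (1989), 263--276.
\bibitem{bl} C. Birkenhake, H. Lange, Complex Abelian Varieties, 2nd ed.,
Springer, 2004.
\bibitem{deb1} O. Debarre, Sur le probl\`eme de Torelli pour les
vari\'et\'es de Prym, Amer. J. Math. 111 (1989), 111--134.
\bibitem{deb2} O. Debarre, Degrees of curves in abelian varieties, Bull. Soc.
Math. France 122 (1994), 343--361.
\bibitem{don} R. Donagi, The tetragonal construction, Bull. Amer. Math. Soc.
4 (1981), 181--185.
\bibitem{el} L. Ein, R. Lazarsfeld, Stability and restrictions of Picard
bundles, with an application to the normal bundles of elliptic curves, in:
Complex Projective Geometry, Cambridge Univ. Press, 1992, 149--156.
\bibitem{fw} G. Faltings, G. W\"ustholz, Diophantine approximations on
projective spaces, Invent. Math. 116 (1994), 109--138.
\bibitem{fs} R. Friedman, R. Smith, The generic Torelli theorem for the Prym
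map, Invent. Math. 67 (1982), 473--490.
\bibitem{hl} D. Huybrechts, M. Lehn, The Geometry of Moduli Spaces of
Sheaves, 2nd ed., Cambridge Univ. Press, 2010.
\bibitem{il} E. Izadi, H. Lange, Counter-examples of high Clifford index to
Prym--Torelli, arXiv:1001.3610.
\bibitem{kan1} V. Kanev, The global Torelli theorem for Prym varieties at a
generic point, Math. USSR-Izv. 20 (1983), 235--258.
\bibitem{kan2} V. Kanev, Recovering of curves with involution by extended
Prym data, Math. Ann. 299 (1994), 391--414.
\bibitem{kri} I. M. Krichever, Methods of algebraic geometry in the theory of
non-linear equations, Russian Math. Surveys 32:6 (1977), 185--213.
\bibitem{lm} R. Laface, C. Mart\'{\i}nez, Isogenies of Prym varieties, Le
Matematiche 72 (2017), 131--140.
\bibitem{mnp} V. Marcucci, J. C. Naranjo, G. P. Pirola, Isogenies of
Jacobians, Algebr. Geom. 3 (2016), 424--440.
\bibitem{mes} J.-F. Mestre, Couples de jacobiennes isog\`enes de courbes
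hyperelliptiques de genre arbitraire, arXiv:0902.3470.
\bibitem{mum} D. Mumford, Prym varieties I, in: Contributions to Analysis,
Academic Press, 1974, 325--350.
\bibitem{smi} B. Smith, Families of explicitly isogenous Jacobians of
variable-separated curves, arXiv:1009.1610.
\bibitem{ver} A. Verra, The Prym map has degree two on plane sextics, in: The
Fano Conference, Univ. Torino, 2004, 735--759.
\bibitem{wel1} G. Welters, Recovering the curve data from a general Prym
variety, Amer. J. Math. 109 (1987), 165--182.
\bibitem{wel2} G. Welters, Curves of twice the minimal class on principally
polarized abelian varieties, Indag. Math. 49 (1987), 87--109.
\end{thebibliography}
\end{document}
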